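\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathscr F}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\mm}{\mathfrak m}

\title{\normalsize\bfseries LARGE DEVIATIONS OF BERRY'S NODAL LENGTHS:\\
THE TWO-THIRDS LAW AND SCARS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the probability that the nodal length of Berry's planar random wave in a square differs from its mean by a fraction $\eps$, as the energy $E$ diverges. The two tails have different exponents: a deficit has probability $\exp(-\Theta(\eps)\sqrt E)$, while an excess has probability $\exp(-\Theta(\eps^{2/3})\sqrt E)$. Conditionally on an excess, nearly all the additional length lies in boundedly many straight strips of width $O(\eps^{1/3})$. The proofs rest on a variational formula showing that these probabilities are computed, to leading exponential order, by Gaussian changes of measure. The variational problem is then analysed through a convexity property of plane waves and a bilinear estimate.

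\noindent{\bf Keywords:} Large Deviations; Nodal Sets; Overcrowding; Random Waves; Scars.

\noindent{\bf AMS Classification:} 60G60, 60F10, 35J05, 42B10.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The model}

{\bf Berry's random wave} $B_E$ is the centred Gaussian field on $\R^2$ with covariance $J_0(2\pi\sqrt E|x-y|)$. It solves $\Delta B_E+4\pi^2EB_E=0$, and is the conjectural local model for eigenfunctions of chaotic systems \cite{Be77}. We set
$$R=2\pi\sqrt E,\qquad B_E(x)=b(Rx),$$
so that $\Delta b+b=0$, and we denote by $\gamma$ the law of $b$ on $\mathcal X=C^\infty(\R^2)$. With $d\theta$ the uniform probability on the unit circle, the Cameron--Martin space $H$ of $\gamma$ consists of the real functions
$$u(z)=\int_{S^1}\hat u(\theta)e^{i\theta\cdot z}\,d\theta,\qquad \|u\|=\|\hat u\|_{L^2(d\theta)}<\infty .$$
We write $\Ent(\nu)$ for the relative entropy of a probability $\nu$ with respect to $\gamma$. For the Gaussian measure with mean $m\in H$ and covariance operator $A$ on $H$,
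\begin{equation}\label{ent}
\Ent(N(m,A))=\tfrac12\|m\|^2+\tfrac12\Tr(A-I-\log A).
\end{equation}

\noindent{\bf Some notation.} Throughout, $Q=[-\frac12,\frac12]^2$ and $|U|$ is the area of $U$. We put $f_x=f(Rx+\cdot)$, $Jh=(h,\nabla h)$ and $x\wedge y=x_1y_2-x_2y_1$. Positive constants $c,C$ may change from line to line.

\subsection{Fluctuations and deviations of nodal sets}

Let $\mathscr L_E(U)=\mathcal H^1(B_E^{-1}(0)\cap U)$. The typical behaviour of this length is described by the following result.

\begin{Thm}[\cite{Be02,NPR}]
One has $\E\mathscr L_E(Q)=\pi\sqrt{E/2}$. As $E\to\infty$, the variance of $\mathscr L_E(Q)$ is asymptotic to $(\log E)/(512\pi)$, and the standardised length converges in law to a standard Gaussian.
\end{Thm}

Joint limits over several domains were found in \cite{PV}. Notarnicola, Peccati and Vidotto \cite{NPV} proved functional limit theorems for discretised and truncated lengths, and pointed to {\bf overcrowding} and concentration estimates as related questions. For fields with faster decay of correlations, see \cite{GP}.

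Less is known far from the mean. Exponential concentration holds for the number of nodal domains of spherical harmonics \cite{NS}, for zeros of stationary processes on the line \cite{BDFZ}, and for the sign distribution of random waves \cite{MW}. Priya \cite{Pr} estimates the probability of extreme overcrowding. Moderate deviations of nodal lengths on the sphere and on the torus are treated in \cite{MRT,MRV}, and \cite{MRV} raises the problem of large deviations for nodal lengths of random eigenfunctions.

\subsection{The main question}

Put $v=1/(2\sqrt2)$ and, for $f\in\mathcal X$,
$$\Lambda_R(U)=\frac{\mathcal H^1(f^{-1}(0)\cap RU)}{vR^2}.$$
For $f=b$ this is $\mathscr L_E(U)/\E\mathscr L_E(Q)$, and its mean is $|U|$.

\medskip
\noindent{\bf Question.} {\it For fixed $\eps>0$, how unlikely are the events $\Lambda_R(Q)\ge1+\eps$ and $\Lambda_R(Q)\le1-\eps$? How does the wave realise an excess of nodal length?}
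\medskip

On a region of area $R^2$ the wave has only $O(R)$ effective degrees of freedom, each of which is felt along an entire line. The usual decomposition into nearly independent blocks is therefore unavailable. We proceed in three steps:
\begin{itemize}
\item[\bf(I)] we replace the conditioned wave by a Gaussian field with essentially no more entropy and the same local statistics;
\item[\bf(II)] we bound the mean nodal length of every Gaussian field of given entropy;
\item[\bf(III)] we construct Gaussian fields that attain the bounds up to constants.
\end{itemize}

\section{Main results}

\subsection{The two tails and the shape of overcrowding}

\begin{Thm}[Two-thirds law]\label{tails}
There are $c,C,\eps_0>0$ such that, for $0<\eps\le\eps_0$ and all $E\ge E_0(\eps)$,
\begin{align*}
e^{-C\eps^{2/3}\sqrt E}&\le\Prob\big(\mathscr L_E(Q)\ge(1+\eps)\,\E\mathscr L_E(Q)\big)\le e^{-c\eps^{2/3}\sqrt E},\\
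e^{-C\eps\sqrt E}&\le\Prob\big(\mathscr L_E(Q)\le(1-\eps)\,\E\mathscr L_E(Q)\big)\le e^{-c\eps\sqrt E}.
\end{align*}
\end{Thm}

Thus an excess is much rarer than a deficit of the same size, although the limit law is symmetric. The next statement locates the excess.

\begin{Thm}[Scars]\label{scars}
For every $\kappa>0$ there is $K$ with the following property. For each sufficiently small $\eps$ there is a division of $Q$ into equal squares, independent of $E$, such that, conditionally on $\Lambda_R(Q)\ge1+\eps$ and with probability tending to one, some union $S$ of these squares is covered by $K$ straight strips of width $K\eps^{1/3}$ and satisfies
$$\Lambda_R(Q\setminus S)\le|Q\setminus S|+\kappa\eps .$$
In particular $\Lambda_R(S)\ge|S|+(1-\kappa)\eps$.
\end{Thm}

\begin{Rem}
The exponent has the following origin. Adding a plane wave to $b$ always \emph{shortens} the nodal set on average, whatever its amplitude. Doing so in a strip of width $w$ costs entropy of order $wR$ and removes a fraction of order $w$ of the length. To gain length, one damps the random waves travelling along the strip and puts in their place a coherent wave of the same intensity. Only directions within an angle $O(w)$ remain in the strip, so this costs $w^2R$, and the gain is of order $w^3$.

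The word ``scar'' is borrowed from the line-like patterns seen in typical samples \cite{OGH,GPS}. Those of Theorem \ref{scars} are macroscopic and are created by the conditioning.
\end{Rem}

\subsection{A Gaussian variational formula}

For an interval $I$ let $I^\eps$ be its open $\eps$-neighbourhood, and set
\begin{align*}
\mathcal P_R(I)&=-R^{-1}\log\Prob(\Lambda_R(Q)\in I),\\
\mathcal G_R(I)&=R^{-1}\inf\big\{\Ent(\nu):\ \nu=N(m,A),\ \|A\|\le R^{2/3},\ \E_\nu\Lambda_R(Q)\in I\big\}.
\end{align*}
The second quantity is a deterministic optimisation problem: the entropy is given by \eqref{ent}, and the constraint by the one-point Kac--Rice formula.

\begin{Thm}\label{var}
For every interval $I$, all $\eps,a>0$ and all large $R$,
$$\min(\mathcal G_R(I^\eps),a)\le\mathcal P_R(I)+\eps,\qquad
\min(\mathcal P_R(I^\eps),a)\le\mathcal G_R(I)+\eps .$$
\end{Thm}

The speed $R$ remains correct far from the mean, down to a deterministic barrier at about $90\%$ of it.

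\begin{Prop}\label{range}
For $E\ge1$, almost surely $\mathscr L_E(Q)\ge2\sqrt E-5$, so that $\Lambda_R(Q)\ge2\sqrt2/\pi-O(1/R)$. On the other hand, $\mathcal P_R(I)$ stays bounded for every open interval $I$ that meets $(2\sqrt2/\pi,\,4/\pi)$.
\end{Prop}

\begin{Rem}
(a) Theorem \ref{var} is in the spirit of nonlinear large deviations \cite{CD,El18,Au}, with the difference that covariances must be optimised as well as means. Its proof uses stochastic localisation as in \cite{El20,EM}. The device of recovering a nonlinear expression after adding large Gaussian noise was suggested by Lata{\l}a's covering argument \cite{La}.

(b) We do not prove that $\mathcal P_R(I)$ converges, nor do we identify optimal constants in Theorem \ref{tails}. We also leave aside the regime $\eps=\eps(E)\to0$ and the tightness question of \cite{NPV}.
\end{Rem}

\section{Proof of the main results}

\subsection{Local limits}

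We use the classical estimate \cite{AH}
\begin{equation}\label{AH}
\int_{B(z,r)}u^2\le Cr\|u\|^2\qquad(u\in H,\ r\ge1).
\end{equation}
Let $\ell$ be a finite real linear combination of values of a function and of its derivatives, and define $k_x\in H$ by $\ell(u_x)=\scal{k_x}{u}$. From \eqref{AH} and the decay of Bessel functions,
\begin{equation}\label{frame}
\int_{2Q}\scal{k_x}{u}^2dx\le\frac{C_\ell}{R}\|u\|^2,\qquad
|\scal{k_x}{k_{x'}}|\le C_\ell(1+R|x-x'|)^{-1/2}.
\end{equation}
We also use the entropy inequality $\E_\nu\Phi\le\Ent(\nu)+\log\E_\gamma e^\Phi$ and its companion
\begin{equation}\label{tilt}
\log\gamma(\mathcal E)\ge-\frac{\Ent(\nu)+\log2}{\nu(\mathcal E)}.
\end{equation}
A \emph{stationary wave} is a stationary random solution $X$ of $\Delta X+X=0$ with $\E X(0)^2<\infty$. Its spectral measure lives on $S^1$, so $\E|\nabla X(0)|^2=\E X(0)^2$. The next lemma is proved in Appendix \ref{appA}.

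\begin{Lem}\label{limits}
Let $\Ent(\nu_R)\le aR$, let $f\sim\nu_R$, and let $x$ be uniform in $Q$ and independent of $f$.
\begin{itemize}
\item[\rm(a)] The laws of $(x,f_x)$ are tight. Every limit has the form $dx\,P_x$, where $P_x$ is the law of a stationary wave for a.e.\ $x$.
\item[\rm(b)] Let $p(x)$ be the mean nodal length per unit area under $P_x$, divided by $v$. Then $p$ is bounded by an absolute constant and, along the same subsequence, $\E\Lambda_R(U)\to\int_Up$ for every rectangle $U\subset Q$.
\item[\rm(c)] If $\nu_R=N(m,A)$ with $\|A\|\le R^{2/3}$, then $\Lambda_R(Q)\to\int_Qp$ in probability.
\end{itemize}
\end{Lem}

We call $p$ a {\bf limit profile} of $(\nu_R)$.

\subsection{Proof of Theorem \ref{var}}

Let $\Ent(\nu_R)\le aR$ and $f\sim\nu_R$. Let $H_0\subset H$ consist of those $u$ for which $\hat u$ is a trigonometric polynomial of degree at most $10R$, and let $f^0$ be the component of $f$ in $H_0$. The entropy inequality gives $\E\|f^0\|^2\le C_aR$.

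Let $\ell$ be a combination of point values. Since $|J_j(r)|\le(r/2)^j/j!$, the vectors $k_x$, $x\in Q$, are within $e^{-R}$ of $H_0$ for large $R$. By the entropy inequality again, $\ell(f_x)-\ell(f^0_x)\to0$ in $L^2$. In this subsection we replace $k_x$ by its projection on $H_0$ and write $u[x]=\scal{k_x}{u}$. The bounds \eqref{frame} persist on $Q$, and give
\begin{equation}\label{cube}
\iint_{Q^2}|\scal{k_x}{k_{x'}}|^3dx\,dx'\le CR^{-3/2}.
\end{equation}

Let $W$ be an independent Brownian motion in $H_0$, and observe $Y_s=sf^0+W_s$. Denote by $\F_s$ the filtration of $Y$, and by $m_s,A_s$ the conditional mean and covariance of $f^0$ given $\F_s$. Fix $t_0>0$ and let $t$ be an independent uniform time in $[t_0,2t_0]$, which we include in all conditionings.

\begin{Lem}\label{gauss}
As $R\to\infty$,
$$\E\int_Q\Big|\E\big[e^{if^0[x]}\,\big|\,\F_t\big]-e^{im_t[x]-\frac12\scal{A_tk_x}{k_x}}\Big|\,dx\longrightarrow0 .$$
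\end{Lem}

\begin{proof}
Constants may depend on $a,t_0,\ell$. Fix $\tau>0$ and put $t'=t+2\tau$ and $V_s(x)=\scal{A_sk_x}{k_x}$.

\emph{Step 1: little changes between $t$ and $t'$.} The filtering equation $dm_s=A_s\,d\widetilde W_s$, with $\widetilde W$ a Brownian motion (see \cite{EM}), gives $\int_0^\infty\E\Tr A_s^2\,ds\le\E\|f^0\|^2$. Hence
\begin{equation}\label{HS}
\E\Tr A_t^2+\E\Tr A_{t'}^2\le CR .
\end{equation}
For any $L^2$-bounded martingale $M$, averaging over $t$ gives
$\E|M_{t'}-M_t|^2\le(2\tau/t_0)\sup_s\E|M_s|^2$.
Applied to $m_s$, together with \eqref{frame}, this yields $\int_Q\E|(m_{t'}-m_t)[x]|^2dx\le C\tau$.

The variable $\zeta=(f^0-m_{t_0})[x]$ equals $-(W_{t_0}[x]-\E[W_{t_0}[x]\,|\,\F_{t_0}])/t_0$, so $\E\zeta^4\le C$. For $s\ge t_0$ we have $V_s(x)=\E[\zeta^2|\F_s]-\E[\zeta|\F_s]^2$. The martingale bound therefore also gives $\E|V_{t'}(x)-V_t(x)|\le C\sqrt\tau$.

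\emph{Step 2: a Stein identity.} Write
$$Y'=\frac{Y_{t+\tau}-Y_t}{\tau}=f^0+G',\qquad Y''=\frac{Y_{t'}-Y_{t+\tau}}{\tau}=f^0+G''.$$
The vectors $G',G''$ are $N(0,\tau^{-1}I)$, independent of each other and of $(f,\F_t)$. Let $\psi_x$ be $\F_t$-measurable with $|\psi_x|\le1$, and set
$$e_x=\psi_xe^{if^0[x]},\qquad e'_x=\psi_xe^{iY'[x]+\|k_x\|^2/2\tau},\qquad e''_x=\psi_xe^{iY''[x]+\|k_x\|^2/2\tau}.$$
Then $e'_x=e_x\mathcal E'_x$ and $e''_x=e_x\mathcal E''_x$, where $\mathcal E'_x,\mathcal E''_x$ are the Wick exponentials of $iG'[x]$ and $iG''[x]$. Consider
$$d_x=e'_x-e_x-ie''_xG'[x]=e_x\big(\mathcal E'_x-1-iG'[x]-iG'[x](\mathcal E''_x-1)\big).$$
The last bracket is centred. Its covariance at $x,x'$ is $e^\sigma-1-\sigma+\sigma(e^\sigma-1)=O_\tau(\sigma^2)$, where $\sigma=\scal{k_x}{k_{x'}}/\tau$. By \eqref{cube},
$$\E\Big\|\int_Qd_xk_x\,dx\Big\|^2\le C_\tau R^{-3/2}.$$
Pair this vector with $Z'=f^0-m_{t'}$, which satisfies $\E\|Z'\|^2\le CR$. We get $\int_Q\E[d_xZ'[x]]dx=O_\tau(R^{-1/4})$. Now $G'=Y'-f^0$, the variables $e'_x,e''_x,Y'$ are $\F_{t'}$-measurable, and $Z'$ is centred given $\F_{t'}$. Thus
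$$\int_Q\E[e_xZ'[x]]\,dx=i\int_Q\E[e''_xV_{t'}(x)]\,dx+O_\tau(R^{-1/4}).$$

We may replace $e''_x$ by $e_x$ on the right. Indeed the difference is $i\,\E\Tr(A_{t'}T)$, with $T=\int_Q(e''_x-e_x)\,k_x\otimes k_x\,dx$. The covariance of $\mathcal E''_x-1$ is $O_\tau(|\sigma|)$, so $\E\|T\|_{HS}^2\le C_\tau R^{-3/2}$ by \eqref{cube}. By \eqref{HS} the difference is $O_\tau(R^{-1/4})$.

By Step 1 we may then replace $t'$ by $t$, at the price of an error $C\sqrt\tau$. Take the supremum over $\psi$, let $R\to\infty$, and then let $\tau\to0$. With $Z=f^0-m_t$, we obtain
\begin{equation}\label{stein}
\E\int_Q\Big|\E\big[e^{iZ[x]}\big(Z[x]-iV_t(x)\big)\,\big|\,\F_t\big]\Big|\,dx\longrightarrow0 .
\end{equation}

\emph{Step 3.} Let $\phi_x(u)=\E[e^{iuZ[x]}|\F_t]$. Applied to $u\ell$ with $0<u\le1$, \eqref{stein} says that $\phi_x'(u)+uV_t(x)\phi_x(u)\to0$ in $L^1(\Prob\otimes dx)$. These $L^1$ norms are bounded uniformly in $u$. Since
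$$|\phi_x(1)-e^{-V_t(x)/2}|\le\int_0^1|\phi_x'(u)+uV_t(x)\phi_x(u)|\,du,$$
dominated convergence ends the proof.
\end{proof}

\begin{Prop}[Gaussian replacement]\label{replace}
Suppose that $\gamma(\mathcal E_R)\ge e^{-aR}$ along a sequence $R\to\infty$, and let $a'>a$. Along a subsequence there are probabilities $\nu''_R$ carried by $\mathcal E_R$, and Gaussian measures $\nu'_R=N(m,A)$ with $\|A\|\le R^{2/3}$, which have entropy at most $a'R$ and a common limit profile.
\end{Prop}

\begin{proof}
Take $\nu_R=\gamma(\cdot|\mathcal E_R)$ above. Let $\nu''_R$ be the conditional law of $f$ given $\F_t$, and let $\nu'_R=N(m_t,A_t\oplus I)$. Taking a marginal decreases relative entropy, and Gaussians minimise it for given mean and covariance. Hence $\Ent(\nu'_R)\le\Ent(\nu''_R)$.

The difference $\E\Ent(\nu''_R)-\Ent(\nu_R)$ is the mutual information between $f$ and the observation. For this Gaussian channel it is at most $t_0\E\|f^0\|^2\le C_at_0R$. If $t_0$ is small, Markov's inequality shows that $\Ent(\nu''_R)\le a'R$ with probability bounded below. By \eqref{HS}, $\|A_t\|\le R^{2/3}$ with probability tending to one.

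We can therefore choose one outcome for each $R$ so that these two bounds hold, $\nu''_R$ is carried by $\mathcal E_R$, and the integral in Lemma \ref{gauss} tends to zero for every $\ell$ with rational points and coefficients. The laws of $(x,f_x)$ under $\nu'_R$ and $\nu''_R$ then have the same limits. Apply Lemma \ref{limits}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{var}]
If either inequality fails along a sequence, we may assume that its right-hand side converges to a finite limit.

For the first one, apply Proposition \ref{replace} to $\mathcal E_R=\{\Lambda_R(Q)\in I\}$. Since $I$ is convex, $\E_{\nu''_R}\Lambda_R(Q)\in I$. So $\E_{\nu'_R}\Lambda_R(Q)\in I^\eps$ for large $R$, a contradiction.

For the second one, take $\nu_R$ nearly optimal in $\mathcal G_R(I)$. By Lemma \ref{limits}, $\nu_R(\Lambda_R(Q)\in I^\eps)\to1$ along a subsequence, and \eqref{tilt} gives a contradiction.
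\end{proof}

\subsection{Study of the Kac--Rice density}

Let $\varphi$ be the standard normal density and $\xi$ a standard Gaussian vector in $\R^2$. For $z=(z_0,z')\in\R\times\R^2$ and a traceless symmetric matrix $M$ with $|M|\le\frac14$, put
$$\Gamma_M(z)=v^{-1}\varphi(z_0)\,\E\big|z'+(\tfrac12I+M)^{1/2}\xi\big| .$$
Let $h$ and $g$ be independent stationary waves, with $g$ centred Gaussian of variance $s^2$ and with gradient covariance $s^2(\frac12I+M)$. By the Kac--Rice formula \cite[Chapter 6]{AW}, applied conditionally on $h$, the nodal intensity of $h+g$ divided by $v$ is
\begin{equation}\label{KR}
\E\,\Gamma_M(Jh(0)/s).
\end{equation}
If $\pm\mu$ are the eigenvalues of $M$, then $\Gamma_M(0)=\frac1{2\pi}\int_0^{2\pi}\sqrt{1+2\mu\cos\omega}\,d\omega$. Moreover $\Gamma_M-\Gamma_0$ is even in $z$, is $O(|M|)$ uniformly, and has second derivatives $O(|M|)$ on $\{|z|\le1\}$. Consequently
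\begin{gather}
-C|M|^2\le\Gamma_M(0)-1\le-c|M|^2,\label{G1}\\
|\Gamma_M(z)-\Gamma_M(0)-\Gamma_0(z)+1|\le C|M|\min(|z|^2,1).\label{G2}
\end{gather}
Let $F(\lambda)$ be the average over $\omega$ of $\Gamma_0(\lambda\cos\omega,-\lambda\sin\omega,0)$. This is the normalised nodal intensity of $b$ plus a plane wave of amplitude $\lambda$ and uniform phase.

\begin{Lem}\label{plane}
One has $F(\lambda)=1-\lambda^4/128+O(\lambda^6)$ near $0$, $F(\lambda)\to2\sqrt2/\pi$ as $\lambda\to\infty$, and $F(\lambda)\le1-c\min(\lambda^4,1)$ for all $\lambda\ge0$.
\end{Lem}

\begin{proof}
Let $q(u)=\E|\sqrt u+\xi_1|$. The derivative $q'(u)=\Prob(|\xi_1|\le\sqrt u)/(2\sqrt u)$ is strictly decreasing, so $q$ is strictly concave. Also $q(u)=\sqrt{2/\pi}\,(1+u/2-u^2/24+O(u^3))$. Writing the norm of a vector as $\pi/2$ times the mean length of its projections,
\begin{equation}\label{G3}
\Gamma_0(z)=\pi\varphi(z_0)\int_0^{2\pi}q(2|z'|^2\cos^2\beta)\frac{d\beta}{2\pi}
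=e^{-z_0^2/2}\Big(1+\frac{|z'|^2}2-\frac{|z'|^4}{16}+O(|z'|^6)\Big).
\end{equation}
Averaging over $\omega$, the coefficient of $\lambda^2$ vanishes and that of $\lambda^4$ is $\frac3{64}-\frac1{32}-\frac3{128}=-\frac1{128}$. As $\lambda\to\infty$, $vF(\lambda)$ differs by $o(1)$ from the average of $\lambda|\sin\omega|\varphi(\lambda\cos\omega)$, which tends to $1/\pi$.

It remains to show that $F(\lambda)<1$ for $\lambda>0$. By Jensen's inequality in \eqref{G3},
$$F(\lambda)<\pi\int_0^{2\pi}\varphi(\lambda\cos\omega)\,q(\lambda^2\sin^2\omega)\frac{d\omega}{2\pi}=\pi\int_\R|y|\,\mathfrak p(0,y)\,dy,$$
where $\mathfrak p$ is the density of $\xi+\lambda(\cos\omega,\sin\omega)$ with $\omega$ uniform. This density is radial, so the right-hand side equals its total mass, which is $1$.
\end{proof}

We extend this inequality to all solutions, with an error measuring how far they are from being one-dimensional. Put
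$$\widetilde\Gamma(z)=\Gamma_0(z)-1-\tfrac12(|z'|^2-z_0^2),\qquad
\mathcal N(h)=\iint_{B(0,4)^2}\big(\nabla h(y)\wedge\nabla h(y')\big)^2dy\,dy' .$$
By \eqref{G3} and the definition of $\Gamma_0$, we have $|\nabla\widetilde\Gamma(z)|\le C\min(|z|^3,|z|)$. Let $\chi$ be the projection on $\R^2$ of the uniform probability on the sphere of radius $\pi$ in $\R^3$. By Archimedes' theorem, the projection of $\chi$ on any line through $0$ is uniform on $[-\pi,\pi]$.

\begin{Lem}\label{local}
Every solution of $\Delta h+h=0$ satisfies
$$\int\widetilde\Gamma(Jh)\,d\chi\le-c\min(|Jh(0)|^4,1)+C\,\mathcal N(h).$$
\end{Lem}

\begin{proof}
Let $\rho\ge\beta$ be the eigenvalues of $\int_{B(0,4)}\nabla h\otimes\nabla h$, so that $\mathcal N=\mathcal N(h)=2\rho\beta$. After a rotation, $\beta=\int_{B(0,4)}(\partial_2h)^2$. The derivatives of $h$ solve the same equation, and $h=-\operatorname{div}\nabla h$. Interior estimates thus give, on $B(0,\pi)$,
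$$|Jh|\le C\sqrt\rho,\qquad|\partial_2h|+|\nabla\partial_2h|\le C\sqrt\beta .$$
The function $u=(h-i\partial_1h)e^{-iy_1}$ satisfies
$$\partial_1u=ie^{-iy_1}\partial_2^2h,\qquad\partial_2u=e^{-iy_1}(\partial_2h-i\partial_1\partial_2h).$$
Hence the plane wave $h_1=\operatorname{Re}(u(0)e^{iy_1})$ obeys $|Jh-Jh_1|\le C\sqrt\beta$ on $B(0,\pi)$. Its amplitude is $\lambda=|u(0)|\le C\sqrt\rho$.

By the choice of $\chi$, $\int\widetilde\Gamma(Jh_1)d\chi=F(\lambda)-1$. Replacing $h_1$ by $h$ changes this integral by at most
$$C\sqrt\beta\,(\lambda+\sqrt\beta)\min\big((\lambda+\sqrt\beta)^2,1\big)\le C\sqrt{\mathcal N}\big(\min(\lambda^2,1)+\sqrt{\mathcal N}\big),$$
where we used $\beta\le\sqrt{\mathcal N}$. Lemma \ref{plane} and Young's inequality give the bound $-c\min(\lambda^4,1)+C\mathcal N$. Finally, $|Jh(0)|^2\le\lambda^2+C\sqrt{\mathcal N}$.
\end{proof}

The error term is controlled by a standard bilinear argument, which goes back to \cite{Fe}. The map $(\theta,\theta')\mapsto\theta+\theta'$ is two-to-one, with Jacobian $|\theta\wedge\theta'|$. So Plancherel's theorem gives, for $u,u'\in H$,
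$$\int_{\R^2}(\nabla u\wedge\nabla u')^2\le C\iint|\theta\wedge\theta'|\,|\hat u(\theta)|^2|\hat u'(\theta')|^2d\theta\,d\theta'\le C\|u\|^2\|u'\|^2 .$$
Taking for $u,u'$ two translates of $m\in H$, we obtain
\begin{equation}\label{null}
\int_Q\mathcal N(m_x)\,dx\le C\|m\|^4/R^2 .
\end{equation}

\subsection{Profiles of Gaussian measures}

We now carry out Step (II). All constants in this subsection are absolute.

\begin{Prop}\label{profile}
Let $0<a\le1$, and let $p$ be a limit profile of Gaussian measures of entropy at most $aR$. Then
$$-Ca\le\int_Q(p-1)\le Ca^{3/2}.$$
Moreover, let $K\ge1$ and divide $Q$ into squares of side $1/\lceil\sqrt{K/a}\,\rceil$. Some union $S$ of these squares is covered by $CK$ strips of width $CK\sqrt a$ and satisfies
$$\int_{Q\setminus S}(p-1)\le CK^{-1/2}a^{3/2}+Ca^2 .$$
\end{Prop}

\begin{proof}
We pass to subsequences freely. For the measure $N(m_0,A)$, write $f=m+g$ with independent
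$$m\sim N(m_0,(A-2)_+),\qquad g\sim N(0,I+B),\qquad B=\min(A,2)-I .$$
Then $\|B\|\le1$. By \eqref{ent} and the equivalence of Gaussian moments,
\begin{equation}\label{split}
\|B\|_{HS}^2\le CaR,\qquad\E\|m\|^2\le CaR,\qquad\E\|m\|^4\le Ca^2R^2 .
\end{equation}

\emph{Step 1: the covariance of $g$ has half a derivative.} This is a form of velocity averaging \cite{GLPS}. Let $k_x,k'_x$ correspond to two values, or first derivatives, at fixed points, and put $D_R(x)=\scal{Bk_x}{k'_x}$. For $\psi\in L^2(Q)$, the integral $\int\psi D_R$ is the Hilbert--Schmidt product of $B$ with an operator whose kernel is bounded by $|\hat\psi(R(\theta-\theta'))|$. The difference $\theta-\theta'$ has density $c\,|k|^{-1}(4-|k|^2)^{-1/2}$ on $\{|k|<2\}$. Therefore
$$\Big|\int\psi D_R\Big|^2\le Ca\int_{|k|<2R}\frac{|\hat\psi(k)|^2\,dk}{|k|\sqrt{4-|k|^2/R^2}}
\le Ca\big(\|\psi\|^2_{\dot H^{-1/2}}+R^{-1/2}\|\psi\|_2^2\big).$$
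For the last inequality, the range $|k|\le R$ gives the first term. On $R<|k|<2R-1$ the weight is $O(R^{-1/2})$. On the remaining annulus we use $\int|\hat\psi(r\theta)|^2d\theta\le C\|\psi\|_2^2/r$, which is the dual of \eqref{AH}.

Let $D_\infty$ be a weak limit of the bounded functions $D_R$ in $L^2(Q)$. The functions $\psi_R=(D_R-D_\infty)1_Q$ tend weakly to zero, hence strongly in $\dot H^{-1/2}$. So $\int\psi_RD_R\to0$, and $D_R\to D_\infty$ strongly in $L^2(Q)$. By duality, $D_\infty$ extends to an element of $\dot H^{1/2}(\R^2)$ of norm at most $C\sqrt a$.

By a diagonal argument, for a.e.\ $x$ the field $g_x$ converges in law to a centred Gaussian solution $g^x$. It is stationary, because translating $g_x$ amounts to moving $x$ by $O(1/R)$ and the convergence is strong. Write the covariance of $\nabla g^x(0)$ as $\frac12I+D(x)$. Then $|D|\le C$ and, using the embedding $\dot H^{1/2}\subset L^4$,
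\begin{equation}\label{half}
\int_Q|D|^4\le Ca^2,\qquad\iint_{Q^2}\frac{|D(x)-D(x')|^2}{|x-x'|^3}\,dx\,dx'\le Ca .
\end{equation}

\emph{Step 2: a pointwise inequality.} By \eqref{AH} and \eqref{split}, the pairs $(x,m_x)$ converge in law to some $(x,h)$. Given $x$, the field $h$ is a stationary wave, and $P_x$ is the law of the independent sum $h+g^x$. Write $\E_x$ for expectation given $x$, and set
$$r(x)=\E_x\min(|Jh(0)|^2,1),\qquad n(x)=\E_x\,\mathcal N(h),\qquad\delta(x)=|D-\tfrac12(\Tr D)I| .$$
By \eqref{AH}, \eqref{null}, \eqref{split} and Fatou's lemma,
\begin{equation}\label{small}
\int_Q\E_x|Jh(0)|^2dx\le Ca,\qquad\int_Qn\le Ca^2 .
\end{equation}

Where $|D|\le\frac1{10}$, formula \eqref{KR} applies with $s^2=1+\Tr D$ and $|M|=\delta/s^2$. Since $\E_x|\nabla h(0)|^2=\E_xh(0)^2$, stationarity gives
$$\E_x\Gamma_0(Jh(0)/s)-1=\E_x\int\widetilde\Gamma(Jh/s)\,d\chi\le-cr^2+Cn,$$
by Lemma \ref{local} and Jensen's inequality. Together with \eqref{G1} and \eqref{G2}, this yields
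\begin{equation}\label{point}
p-1\le-cr^2-c\delta^2+C\delta r+C(n+|D|^4).
\end{equation}
Where $|D|>\frac1{10}$ the same inequality holds, because $p$, $r$ and $\delta$ are bounded.

In the other direction, \eqref{G1}, \eqref{G2} and $\Gamma_0(z)\ge1-C|z|^2$ give $p-1\ge-C(\E_x|Jh(0)|^2+|D|^2)$. This is trivially true where $|D|>\frac1{10}$. By \eqref{half} and \eqref{small}, $\int_Q(p-1)\ge-Ca$.

\emph{Step 3: energy travels along lines.} The functions $x\mapsto m(Rx)$, with values in $L^2(\Prob)$, are bounded in $L^2_{\rm loc}$ and are annihilated by $R^{-2}\Delta+1$. Their semiclassical defect measure is therefore carried by unit frequencies $\theta$ and is invariant under $(x,\theta)\mapsto(x+s\theta,\theta)$. (See \cite[Chapter 5]{Zw}; the proofs are the same for Hilbert-valued functions.) Hence there is a measure $\mm$ on straight lines such that, vaguely,
$$\E\,m(Rx)^2\,dx\longrightarrow\int\mathcal H^1|_{\mathfrak l}\;d\mm(\mathfrak l).$$
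We keep only the lines that meet $Q$. By \eqref{AH} and \eqref{split} their total mass is at most $Ca$.

Divide $Q$ into closed squares $q$ of side $w$. Let $\mm(q)$ be the mass of the lines meeting $q$, and let $r_q,\delta_q$ be the averages of $r,\delta$ over $q$. By Fatou's lemma,
$$w^2r_q\le2\int_q\E_xh(0)^2dx\le Cw\,\mm(q).$$
Insert $\int_q\delta r=\int_q(\delta-\delta_q)r+r_q\int_q\delta$ in \eqref{point}. By Young's inequality the two negative terms absorb the factors $r$ and $\delta$, and we are left with
$$\int_q(p-1)\le C\int_q|\delta-\delta_q|^2+C\,\mm(q)^2+C\int_q(n+|D|^4).$$
By \eqref{half}, $\sum_q\int_q|\delta-\delta_q|^2\le Cwa$. So, for every union $U$ of squares,
\begin{equation}\label{cells}
\int_U(p-1)\le Cwa+Ca^2+C\sum_{q\subset U}\mm(q)^2 .
\end{equation}
A line meets at most $C/w$ squares, so the last sum is at most $Ca^2/w$. Choosing $w$ of order $\sqrt a$ gives $\int_Q(p-1)\le Ca^{3/2}$.

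\emph{Step 4: heavy lines.} Now take $w=1/\lceil\sqrt{K/a}\,\rceil$. Let $d(\mathfrak l,\mathfrak l')$ be the Hausdorff distance between the intersections of two lines with $B(0,2)$. Suppose they meet a common square and form an angle $\alpha$. Then $d\le C(w+\alpha)$, and they have at most $C/(w+\alpha)$ squares in common. In all cases they thus share at most $C/(w+d)$ squares.

Call a line \emph{heavy} if the ball of radius $K\sqrt a$ around it has $\mm$-mass at least $a/K$. Let $S$ be the union of the squares met by heavy lines. A maximal family of heavy lines at mutual distances greater than $2K\sqrt a$ has at most $CK$ members. So $S$ is covered by $CK$ strips of width $CK\sqrt a$.

The other squares are met only by lines $\mathfrak l$ that are not heavy. Splitting according to whether $d(\mathfrak l,\mathfrak l')\le K\sqrt a$,
$$\sum_{q\not\subset S}\mm(q)^2\le C\int_{\mathfrak l\text{ not heavy}}\int\frac{d\mm(\mathfrak l')\,d\mm(\mathfrak l)}{w+d(\mathfrak l,\mathfrak l')}
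\le Ca\Big(\frac a{Kw}+\frac a{K\sqrt a}\Big)\le CK^{-1/2}a^{3/2}.$$
The last assertion now follows from \eqref{cells}.
\end{proof}

\subsection{Coherent beams}\label{beams}

We turn to Step (III). Given a real function $\lambda\in C_c^\infty(\R)$, write $\lambda(s)=\int\tilde\lambda(k)e^{iks}dk$ and define
$$m^\lambda(z)=\operatorname{Re}\int_{|k|\le R/2}\tilde\lambda(k)\,e^{i(z_1\sqrt{1-k^2/R^2}+z_2k/R)}\,dk .$$
Then $m^\lambda\in H$ and $\|m^\lambda\|^2\le CR\|\lambda\|_2^2$. Moreover $m^\lambda(Rx+y)=\lambda(x_2)\cos(Rx_1+y_1)+o(1)$, locally uniformly with all derivatives in $y$. So the local limit of $m^\lambda$ at $x$ is a plane wave of amplitude $|\lambda(x_2)|$ and uniform phase.

Fix an even, nonzero $\psi\in C_c^\infty(-1,1)$ with $0\le\psi\le1$.

\begin{Prop}\label{build}
For each small $w>0$ there are Gaussian measures with $\|A\|\le1$, of entropy at most $CwR$, whose limit profile satisfies $\int_Q(p-1)\le-cw$. There are also Gaussian measures with $\|A\|\le1$, of entropy at most $Cw^2R$, whose limit profile satisfies $\int_Q(p-1)\ge cw^3$.
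\end{Prop}

\begin{proof}
For the first claim take $N(m^\lambda,I)$ with $\lambda=\psi(\cdot/w)$. Then $p(x)=F(\psi(x_2/w))$, and Lemma \ref{plane} applies. We prove the second claim in two steps.

\emph{Step 1: exchanging noise for a coherent wave.} Let $L(t,\sigma)$ be the Kac--Rice intensity, divided by $v$, for a plane wave $\sqrt{2t}\cos(y_1+\omega)$ with uniform phase, plus Gaussian noise whose 1-jet has covariance $\operatorname{diag}(1-\sigma,\frac12-\sigma,\frac12)$. The function $L$ is smooth on $[0,\infty)\times[0,\frac18]$, and its derivatives grow at most polynomially in $t$. By Lemma \ref{plane} and \eqref{G1},
$$L(t,0)=1-t^2/32+O(t^3),\qquad L(0,\sigma)=1+O(\sigma^2).$$
In particular $\nabla L(0,0)=0$ and $\partial_t^2L(0,0)=-1/16$.

If $t$ is exponentially distributed with mean $\sigma$, the plane wave is Gaussian with jet covariance $\operatorname{diag}(\sigma,\sigma,0)$. The total jet then has the law of $Jb(0)$, so $\E L(t,\sigma)=1$. Expanding this identity around $t=\sigma$ gives $L(\sigma,\sigma)=1+\sigma^2/32+O(\sigma^3)$. Hence, for small $t$ and $\sigma$,
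\begin{equation}\label{gain}
L(t,\sigma)\ge1+\frac{t^2}{32}-C(t+\sigma)|t-\sigma|-Ct^3 .
\end{equation}

\emph{Step 2: the measure.} Let $\alpha=\eta w$, where $\eta$ is a small constant to be fixed. Choose a smooth $\vartheta:S^1\to[0,1]$, invariant under $\theta\mapsto-\theta$ and supported within an angle $\alpha$ of $\pm(1,0)$, such that $\tau=\frac12\int\vartheta^2d\theta$ is of order $\alpha$. Let $\mathsf D$ be $-i$ times the angular derivative on $S^1$, and let
$$\mathcal K=\vartheta\,\psi^2\big(\mathsf D/(wR)\big)\,\vartheta$$
act on $\hat u$. This operator preserves $H$ and satisfies $0\le\mathcal K\le I$. Its trace is $2\tau\sum_{j\in\mathbb Z}\psi^2(j/(wR))\le C\alpha wR$ for large $R$. Put
$$\nu_R=N\big(m^\lambda,\ I-\tfrac12\mathcal K\big),\qquad\lambda=\sqrt{2\tau}\,\psi(\cdot/w).$$
By \eqref{ent}, $\Ent(\nu_R)\le C\alpha wR$.

The operator $\psi^2(\mathsf D/(wR))$ is an integral of rotations of angle $s/(wR)$ against a Schwartz function of $s$, namely the Fourier transform of $\psi^2$. Such a rotation multiplies $e^{-i\theta\cdot(Rx+y)}$ by $e^{\pm is(x\wedge\theta)/w}+o(1)$. It follows that the centred part of the field converges at $x$ to the stationary Gaussian wave with spectral density
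$$1-\tfrac12\vartheta(\theta)^2\,\psi^2\big((x\wedge\theta)/w\big).$$
Define
$$t(x)=\tau\psi^2(x_2/w),\qquad\sigma(x)=\tfrac12\int\vartheta(\theta)^2\psi^2\big((x\wedge\theta)/w\big)d\theta .$$
Both functions are $O(\alpha)$ and vanish unless $|x_2|\le2w$. On the support of $\vartheta$ we have $x\wedge\theta=\pm x_2+O(\alpha)$, so $|t-\sigma|\le C\eta\alpha$.

The limiting noise has variance $1-\sigma$. Its gradient covariance differs from $\operatorname{diag}(\frac12-\sigma,\frac12)$ by a traceless matrix of size $O(\alpha^2)$. By \eqref{G1}, the derivative of the intensity in traceless directions vanishes at $t=\sigma=0$, so it is $O(\alpha)$ here. Thus $p=L(t,\sigma)+O(\alpha^3)$ on $\{|x_2|\le2w\}$, while $p=1$ elsewhere. By \eqref{gain},
$$\int_Q(p-1)\ge(c-C\eta-C\alpha)\,\alpha^2w .$$
It suffices to fix $\eta$ small enough.
\end{proof}

\subsection{Proofs of Theorem \ref{tails} and Theorem \ref{scars}}

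\begin{proof}[Proof of Theorem \ref{tails}]
For the lower bounds, apply Proposition \ref{build} with $w$ a large multiple of $\eps^{1/3}$ for the excess, or of $\eps$ for the deficit. By Lemma \ref{limits}(c), the event in question has probability tending to one under the resulting measures. Then use \eqref{tilt}.

For the upper bounds, suppose that $\Prob(\Lambda_R(Q)\ge1+\eps)\ge e^{-aR}$ along a sequence, with $a\le\frac12$. Proposition \ref{replace} provides Gaussian measures of entropy at most $2aR$ whose limit profile satisfies $\int_Q(p-1)\ge\eps$. By Proposition \ref{profile}, $\eps\le Ca^{3/2}$. For the event $\Lambda_R(Q)\le1-\eps$, the same argument gives $\eps\le Ca$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scars}]
By Theorem \ref{tails}, the conditioning event has probability at least $e^{-C_1\eps^{2/3}R}$ for large $R$. Put $a=3C_1\eps^{2/3}$. Choose $K$ large, depending on $\kappa$, so that the last bound of Proposition \ref{profile} is smaller than $\kappa\eps$ for all small $\eps$.

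Use the grid of that proposition. Let $\mathcal S$ be the finite family of unions of squares that are covered by $CK$ strips of width $CK\sqrt a$, and let
$$\mathcal E_R=\big\{\Lambda_R(Q\setminus S)>|Q\setminus S|+\kappa\eps\ \text{ for all }S\in\mathcal S\big\}.$$
Suppose that $\Prob(\mathcal E_R)\ge e^{-2C_1\eps^{2/3}R}$ along a sequence. The conditions defining $\mathcal E_R$ are linear in $\Lambda_R$, so they hold in mean under every measure carried by $\mathcal E_R$. Proposition \ref{replace} then gives Gaussian measures of entropy at most $aR$ with $\int_{Q\setminus S}(p-1)\ge\kappa\eps$ for all $S\in\mathcal S$. This contradicts Proposition \ref{profile}.

Hence the conditional probability of $\mathcal E_R$ is at most $e^{-C_1\eps^{2/3}R}$ for large $R$. The theorem follows after enlarging $K$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{limits}}\label{appA}

We need the entropic Brascamp--Lieb inequality; see \cite{CC}. Let $\mu$ be a measure on unit vectors of $H$ with $\int\scal{e}{u}^2d\mu(e)\le\|u\|^2$ for all $u$, and let $\nu_e$ be the law of $\scal{e}{f}$ under $\nu$. Then
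$$\int\Ent(\nu_e)\,d\mu(e)\le\Ent(\nu),$$
the entropies on the left being relative to $N(0,1)$. Indeed, the Fisher information of $\nu_e$ is at most $\E_\nu\scal{e}{\nabla\log(d\nu/d\gamma)}^2$. One integrates this bound in $\mu$, and then along the Ornstein--Uhlenbeck semigroup.

Let $\partial$ be any product of derivatives in unit directions. Then $\|\partial u\|\le\|u\|$, so $\ell(u)=\partial u(0)$ satisfies \eqref{frame}'s first bound with an absolute constant, and $\|k_x\|\le1$. Take for $\mu$ the image of $cR\|k_x\|^2dx$ under $x\mapsto k_x/\|k_x\|$. The one-dimensional entropy inequality, with $\Phi(y)=y^2/4$ and $\Phi(y)=\frac12\log^-|y|$, gives
\begin{equation}\label{moments}
\int_{2Q}\E\,(\partial f(Rx))^2dx\le C(1+a),\qquad\int_{2Q}\E\log^-|f(Rx)|\,dx\le C(1+a).
\end{equation}

\emph{Proof of} (a). Tightness follows from \eqref{moments} and the Sobolev embedding. Translating $f_x$ by $y$ amounts to moving $x$ by $y/R$, so the limits $P_x$ are stationary. By Fatou's lemma, $X(0)^2$ and $\log^-|X(0)|$ are $P_x$-integrable for a.e.\ $x$. In particular $X\not\equiv0$ almost surely.

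\emph{Proof of} (b). For $e\in S^1$, let $n_e(X)$ be the number of zeros of $X$ on the segment $[0,e]$. Let $M_\rho(X)$ be the maximum modulus of the entire function $z\mapsto X(ze)$ on $\{|z|\le\rho\}$. By Taylor's formula and \eqref{moments}, $\int_{2Q}\E M_\rho(f_x)^2dx\le C(1+a)e^{2\rho}$. Jensen's formula gives, for $\rho>1$,
$$n_e(X)\log\rho\le\log^+M_\rho(X)+\log^-|X(0)| .$$
So for any event $\mathcal A$ of the pair $(x,f)$, with $x$ uniform in $2Q$,
$$\E[n_e(f_x)1_{\mathcal A}]\le\frac{C_a}{\log\rho}+C_{a,\rho}\,\Prob(\mathcal A)^{1/2}.$$
The variables $n_e(f_x)$ are therefore uniformly integrable, uniformly in $e$.

The nodal set of a nonzero solution is a locally finite union of analytic arcs, with isolated singular points. Almost every line in a given direction meets it transversally. By stationarity, $n_e$ is thus continuous at $P_x$-almost every $X$.

By Crofton's formula, $v\Lambda_R(U)$ lies between the values of $\frac\pi2\iint n_e(f_x)\,de\,dx$ obtained by integrating $x$ over $U$ shrunk and enlarged by $1/R$. Likewise $vp(x)=\frac\pi2\int\E_{P_x}n_e\,de$. The convergence of $\E\Lambda_R(U)$ follows.

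To bound $p$, note that $\E_{P_x}M_\rho^2\le e^{2\rho}\,\E_{P_x}X(0)^2$. Count the zeros on $[0,\rho e/2]$ by Jensen's formula. By stationarity,
$$\tfrac12\rho\log2\cdot\E_{P_x}n_e\le\rho+\tfrac12\log\E_{P_x}X(0)^2+\E_{P_x}\log^-|X(0)| .$$
Letting $\rho\to\infty$ gives $\E_{P_x}n_e\le2/\log2$.

\emph{Proof of} (c). For bounded $\psi$, the Gaussian Poincar\'e inequality and \eqref{frame} bound the variance of $\int_Q\psi(x)e^{i\ell(f_x)}dx$ by $C\|A\|/R$, which tends to zero. So the random measures $\int_Q\delta_{(x,f_x)}dx$ converge in probability to $dx\,P_x$. Apply this to the truncations $\min(n_e,j)$, $j\in\mathbb N$, and conclude by uniform integrability. \qed

\section{Proof of Proposition \ref{range}}

The first part uses P\'olya's method of parallel coordinates \cite{Po}; distance functions were applied to nodal lengths in \cite{Sa}. Almost surely $b$ has no singular zero. The set $Z=(b^{-1}(0)\cap RQ)\cup\partial(RQ)$ then consists of one component containing $\partial(RQ)$ and finitely many Jordan curves. Each curve surrounds a nodal domain. By the Faber--Krahn and isoperimetric inequalities, its length $l$ is at least $2\pi j_0>\pi^2$, where $j_0$ is the first zero of $J_0$.

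By \cite{SN}, the outer and inner parallel curves at distance $t$ have lengths at most $l+2\pi t$ and $(l-2\pi t)_+$. So, for $t\le\pi/2$, the $t$-neighbourhood of such a curve has area at most $2tl$. The $t$-neighbourhood of any connected compact set of length $l$ has area at most $2tl+\pi t^2$. With $d=\operatorname{dist}(\cdot,Z)$, we deduce that
$$V(t):=|\{d\le t\}\cap RQ|\le2t\,\mathcal H^1(Z)+\pi t^2\qquad(t\le\pi/2).$$

On each component of $RQ\setminus Z$, $|b|$ is a positive solution of $\Delta u+u=0$. The first Dirichlet eigenvalue there is thus at least $1$, and $\phi=\sin(\min(d,\pi/2))$ satisfies $\int_{RQ}|\nabla\phi|^2\ge\int_{RQ}\phi^2$. Consequently
$$R^2\le\int_{RQ}\big(|\nabla\phi|^2+1-\phi^2\big)=\int_0^{\pi/2}2\sin(2t)\,V(t)\,dt\le\pi\,\mathcal H^1(Z)+5 .$$
Since $\mathcal H^1(Z)\le R\,\mathscr L_E(Q)+4R$, we obtain $\mathscr L_E(Q)\ge2\sqrt E-5$ for $E\ge1$.

For the second part, take $\lambda$ equal to a constant $\lambda_0$ on $[-\frac12,\frac12]$ in Section \ref{beams}. The measures $N(m^\lambda,I)$ have entropy $O(R)$ and profile $F(\lambda_0)$. By Lemma \ref{plane}, this takes every value in $(2\sqrt2/\pi,1]$.

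Adding to the mean the same beam rotated by a right angle produces the local limit
$$b+\lambda_0\big(\cos(y_1+\omega_1)+\cos(y_2+\omega_2)\big),$$
with independent uniform phases. The nodal set of the bracket is a square grid, with length $\sqrt2/\pi=4v/\pi$ per unit area. Regular zeros persist under small perturbations, so the profile has lower limit at least $4/\pi$ as $\lambda_0\to\infty$. By \eqref{KR} it is continuous in $\lambda_0$, and it equals $1$ at $\lambda_0=0$. Hence it takes every value in $[1,4/\pi)$. Lemma \ref{limits}(c) and \eqref{tilt} complete the proof. \qed

\begin{thebibliography}{BDFZ20}
\small
\bibitem[AH76]{AH} S. Agmon and L. H\"ormander. Asymptotic properties of solutions of differential equations with simple characteristics. \emph{J. Analyse Math.} 30, 1976.
\bibitem[Au19]{Au} F. Augeri. A transportation approach to the mean-field approximation. arXiv:1903.08021.
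\bibitem[AW09]{AW} J.-M. Aza\"is and M. Wschebor. \emph{Level Sets and Extrema of Random Processes and Fields}. Wiley, 2009.
\bibitem[BDFZ20]{BDFZ} R. Basu, A. Dembo, N. Feldheim and O. Zeitouni. Exponential concentration for zeroes of stationary Gaussian processes. \emph{Int. Math. Res. Not.}, 2020.
\bibitem[Be77]{Be77} M. V. Berry. Regular and irregular semiclassical wavefunctions. \emph{J. Phys. A} 10, 1977.
\bibitem[Be02]{Be02} M. V. Berry. Statistics of nodal lines and points in chaotic quantum billiards: perimeter corrections, fluctuations, curvature. \emph{J. Phys. A} 35, 2002.
\bibitem[CC09]{CC} E. Carlen and D. Cordero-Erausquin. Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities. \emph{Geom. Funct. Anal.} 19, 2009.
\bibitem[CD16]{CD} S. Chatterjee and A. Dembo. Nonlinear large deviations. \emph{Adv. Math.} 299, 2016.
\bibitem[El18]{El18} R. Eldan. Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations. \emph{Geom. Funct. Anal.} 28, 2018.
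\bibitem[El20]{El20} R. Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. \emph{Probab. Theory Related Fields} 176, 2020.
\bibitem[EM22]{EM} A. El Alaoui and A. Montanari. An information-theoretic view of stochastic localization. \emph{IEEE Trans. Inform. Theory} 68, 2022.
\bibitem[Fe70]{Fe} C. Fefferman. Inequalities for strongly singular convolution operators. \emph{Acta Math.} 124, 1970.
\bibitem[GLPS88]{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis. Regularity of the moments of the solution of a transport equation. \emph{J. Funct. Anal.} 76, 1988.
\bibitem[GP25]{GP} L. Gass and G. Peccati. Tightness of stationary nodal measures. arXiv:2512.17524.
\bibitem[GPS26]{GPS} L. Gass, G. Peccati and M. Stecconi. Scars in random waves and the FGF 1/2 universality class. arXiv:2606.07842.
\bibitem[La06]{La} R. Lata{\l}a. Estimates of moments and tails of Gaussian chaoses. \emph{Ann. Probab.} 34, 2006.
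\bibitem[MRT20]{MRT} C. Macci, M. Rossi and A. P. Todino. Moderate deviation estimates for nodal lengths of random spherical harmonics. arXiv:2006.05290.
\bibitem[MRV22]{MRV} C. Macci, M. Rossi and A. Vidotto. Non-universal moderate deviation principle for the nodal length of arithmetic random waves. arXiv:2206.15108.
\bibitem[MW26]{MW} S. Muirhead and I. Wigman. Sign-balance of random Laplace eigenfunctions. arXiv:2604.22567.
\bibitem[NPR19]{NPR} I. Nourdin, G. Peccati and M. Rossi. Nodal statistics of planar random waves. \emph{Comm. Math. Phys.} 369, 2019.
\bibitem[NPV23]{NPV} M. Notarnicola, G. Peccati and A. Vidotto. Functional convergence of Berry's nodal lengths: approximate tightness and total disorder. \emph{J. Stat. Phys.} 190, 2023. arXiv:2208.07580.
\bibitem[NS09]{NS} F. Nazarov and M. Sodin. On the number of nodal domains of random spherical harmonics. \emph{Amer. J. Math.} 131, 2009.
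\bibitem[OGH87]{OGH} P. O'Connor, J. Gehlen and E. J. Heller. Properties of random superpositions of plane waves. \emph{Phys. Rev. Lett.} 58, 1987.
\bibitem[Po60]{Po} G. P\'olya. Two more inequalities between physical and geometrical quantities. \emph{J. Indian Math. Soc.} 24, 1960.
\bibitem[Pr20]{Pr} L. Priya. Overcrowding estimates for zero count and nodal length of stationary Gaussian processes. Preprint, 2020.
\bibitem[PV20]{PV} G. Peccati and A. Vidotto. Gaussian random measures generated by Berry's nodal sets. \emph{J. Stat. Phys.} 178, 2020.
\bibitem[Sa01]{Sa} A. Savo. Lower bounds for the nodal length of eigenfunctions of the Laplacian. \emph{Ann. Global Anal. Geom.} 19, 2001.
\bibitem[SN59]{SN} B. Sz.-Nagy. \"Uber Parallelmengen nichtkonvexer ebener Bereiche. \emph{Acta Sci. Math. (Szeged)} 20, 1959.
\bibitem[Zw12]{Zw} M. Zworski. \emph{Semiclassical Analysis}. American Mathematical Society, 2012.
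\end{thebibliography}

\end{document}
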